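\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\begin{document}

\title{On Darboux transformations, Stieltjes relations and the general Schr\"odinger operator with trivial monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
All Schr\"odinger operators with trivial monodromy in the complex plane are described, with no assumption on the growth of the potential or the number of its poles. It is proved that they are exactly the limits of the Darboux transforms of the free operator, and that an explicit Fredholm determinant parametrises them by arbitrary entire functions. As a corollary, the generalised Stieltjes relations characterise the closure of the set of solutions of the Painlev\'e-IV hierarchy. Sharp bounds for the order of growth are found and applied to the KdV equation with infinitely many poles.
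\end{abstract}

\section{Introduction and formulation of the results.}

In 1986 Duistermaat and Gr\"unbaum \cite{DG} discovered that a condition on the complex singularities of a Schr\"odinger operator can force it to be exactly solvable. Let
$$L=-\frac{d^2}{dz^2}+u(z),$$
where $u$ is meromorphic in $\C$. One says that $L$, or $u$, has {\it trivial monodromy} if every solution of $L\psi=\lambda\psi$ is meromorphic in $\C$ for every $\lambda$. By \cite{DG} this means that at each pole $z_0$, for some positive integer $n$,
\begin{equation}\label{loc}
u=\frac{n(n+1)}{(z-z_0)^2}+\sum_{j\ge0}c_j(z-z_0)^j,\qquad c_1=c_3=\dots=c_{2n-1}=0 .
\end{equation}
The property is preserved by the {\it Darboux transformation at the level} $\lambda_0$,
$$u=\lambda_0+f'+f^2\ \longmapsto\ \lambda_0-f'+f^2 .$$
The theorem of Duistermaat and Gr\"unbaum says that a rational potential which decays at infinity and has trivial monodromy is obtained from $u=0$ by finitely many such transformations at the level zero. These are the {\it Adler--Moser potentials} \cite{AM}.

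Oblomkov \cite{O} proved a similar theorem for quadratic growth, with the harmonic oscillator as the starting point. Gesztesy and Weikard \cite{GW} showed that the elliptic potentials with trivial monodromy are finite-gap. Veselov \cite{V} found a different family, built from the Painlev\'e-IV transcendents. For sextic growth Gibbons and Veselov \cite{GV} found potentials which cannot be reached by Darboux transformations from the natural basic ones, and they called the description of all potentials with trivial monodromy ``probably a hopeless question''. Indeed, by the Mittag-Leffler theorem the conditions (\ref{loc}) can be met on any discrete set, so one does not expect any global structure.

We show that the Duistermaat--Gr\"unbaum theorem holds for all these potentials once limits are allowed. We say that a sequence of meromorphic functions {\it converges} if it does so locally uniformly outside some discrete set.

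\begin{theorem}
A meromorphic potential has trivial monodromy if and only if it is a limit of Adler--Moser potentials.

More generally, fix any potential $u_0$ with trivial monodromy and any $\lambda_0\in\C$. The meromorphic potentials with trivial monodromy are exactly the meromorphic limits of the potentials obtained from $u_0$ by finitely many Darboux transformations at the level $\lambda_0$.
\end{theorem}

Thus every Darboux orbit is dense. To explain what this gives for the Painlev\'e equations, recall that the {\it PIV hierarchy} consists of the dressing chains \cite{VS}
\begin{equation}\label{dc}
(f_i+f_{i+1})'=f_i^2-f_{i+1}^2+\alpha_i,\qquad i=1,\dots,N,\quad f_{N+1}=f_1,
\end{equation}
of odd period $N$. The fourth Painlev\'e equation corresponds to $N=3$ and $\sum\alpha_i=-2$. A meromorphic function $f$ satisfies the {\it generalised Stieltjes relations} if its poles are simple, its residues are integers, and at each pole with residue $n$
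\begin{equation}\label{st}
{\rm Res}\,f^2={\rm Res}\,f^4=\dots={\rm Res}\,f^{2|n|}=0 .
\end{equation}
Veselov \cite{V} proved that (\ref{st}) holds for $f=f_1$ whenever $(f_i)$ is a meromorphic solution of (\ref{dc}). He proved the converse for rational $f$ of at most linear growth, and asked how strong the relations are for transcendental $f$. Without any restriction on growth the answer is as follows.

\begin{theorem}
Fix $\alpha\in\C$. A meromorphic function satisfies the generalised Stieltjes relations if and only if it is a limit of components $f_1$ of meromorphic solutions of odd dressing chains with $\sum\alpha_i=\alpha$. For $\alpha=0$ these solutions can be taken rational.
\end{theorem}

Both theorems rest on a parametrisation in which the poles do not appear at all. After a shift we may assume that $u$ is regular at $0$. The Riccati equation $f'+f^2=u+k^2$ has a unique formal solution $f=k+\sum_{j\ge1}f_j(z)k^{-j}$, given by
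\begin{equation}\label{rec}
2f_1=u,\qquad 2f_{j+1}=-f_j'-\sum_{i=1}^{j-1}f_if_{j-i}.
\end{equation}
Put $m_j=f_j(0)$ and consider the {\it formal Weyl function} and its Borel transform
$$m(k)=k+\sum_{j\ge1}m_jk^{-j},\qquad M(x)=\sum_{j\ge1}m_j\frac{x^j}{j!}.$$
In the opposite direction, for a given $M$ with $M(0)=0$ let $F$ be the solution of the Volterra equation
\begin{equation}\label{F}
F(x,y)+\int_0^y\frac{M(y-s)-M(s-y)}2\,F(x,s)\,ds=\frac{M(y-x)-M(-y-x)}2,
\end{equation}
and let $\tau_M$ be its Fredholm determinant on the segment $[0,z]$:
\begin{equation}\label{tau}
\tau_M(z)=1+\sum_{n\ge1}\frac{(-1)^n}{n!}\int_0^z\!\!\dots\!\int_0^z\det\big(F(x_a,x_b)\big)_{a,b=1}^n\,dx_1\dots dx_n .
\end{equation}

\begin{theorem}
The map $u\mapsto M$ is a bijection between the potentials with trivial monodromy which are regular at $0$ and all entire functions which vanish at $0$. The function $\tau_M$ is entire, and the inverse map is
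$$u=-2(\log\tau_M)''.$$
\end{theorem}

For example, $M=(e^{x/a}-1)/a$ gives $F=ye^{-x/a}/a^2$, $\tau_M=(1+z/a)e^{-z/a}$ and $u=2/(z+a)^2$.

This correspondence controls growth. Let $\rho$ and $\sigma$ be the orders of $\tau_M$ and $M$ respectively, each replaced by $1$ if it is smaller than $1$. We call $\rho$ the {\it order} of the potential. It does not depend on the choice of the origin.

\begin{theorem}
For every potential with trivial monodromy
$$\sigma\le\rho\le2\sigma .$$
The equality $\rho=2\sigma$ holds for $u=z^d$, and the equality $\rho=\sigma$ occurs for every finite value of $\rho>1$.
\end{theorem}

Airault, McKean and Moser \cite{AMM} met the conditions (\ref{loc}) as the constraints on the poles of rational and elliptic solutions of the KdV equation
\begin{equation}\label{kdv}
4u_t=u_{zzz}-6uu_z .
\end{equation}
We can now say up to which order of growth these conditions are sufficient for solvability.

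\begin{theorem}
Every potential with trivial monodromy of order $\rho<3/2$ is the initial value of a solution $-2\partial_z^2\log\tau(z,t)$ of (\ref{kdv}) with $\tau$ entire in $\C^2$.

For every finite $\rho>3/2$ there is a potential with trivial monodromy of order $\rho$, regular on the real axis, for which the Cauchy problem has no holomorphic solution near any real point.
\end{theorem}

The closest earlier work is Domrin's local inverse scattering theory \cite{D1,D2,D3}. Using a different normalisation of the formal data, he proved that data in a Gevrey class less than $1$ produce a meromorphic potential with trivial monodromy and an entire $\tau$-function, and he discussed the order of this function. He also proved that the local Cauchy problem for KdV is solvable exactly for the data of Gevrey class $1/3$. These results start from a condition on the formal data. Our main step (Lemma 3) goes the other way and derives such a condition from trivial monodromy alone.

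The algebra in Section 2 is that of Sato and of Segal and Wilson \cite{SW}. The function $2M'(-2x)$ is the formal version of Simon's $A$-function \cite{Si}, and (\ref{tau}) is a form of the Gelfand--Levitan determinant. Lemma 3 uses the Ramis--Sibuya way of obtaining Gevrey estimates (see \cite{Sib}). Lemma 5 adapts to divergent series the density of polynomial loops \cite{PS}, which underlies the case of convergent $m(k)$.

\section{The formal Weyl function and the determinant formula.}

In this section all series are formal. By (\ref{rec}), $m_j$ equals $(-1)^{j-1}2^{-j}u^{(j-1)}(0)$ plus a polynomial in the lower derivatives. Hence $u\mapsto m$ is a bijection from $\C[[z]]$ onto $k+k^{-1}\C[[k^{-1}]]$. The series
$$\psi=\exp\int_0^zf\,dz=e^{kz}\Big(1+\sum_{j\ge1}a_j(z)k^{-j}\Big)$$
satisfies $L\psi=-k^2\psi$, $\psi(0)=1$, $\psi'(0)=m$, and $u=2a_1'$. Regard it as a power series in $z$ with coefficients in $\C((k^{-1}))$. By the equation, all these Taylor coefficients lie in
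$$W=\C[k^2]+\C[k^2]\,m .$$
The space $W$ has a unique basis of the form
$$\phi_n=k^n+\sum_{j\ge1}G_{jn}k^{-j},\qquad n\ge0,$$
and it contains no non-zero series $O(k^{-1})$. Clearly $G_{jn}=0$ for even $n$. For odd $n$, expanding $k^{n-1}m$ in this basis gives
\begin{equation}\label{G}
G_{jn}+\sum_{i\ {\rm odd},\ i<n}m_iG_{j,n-1-i}=m_{j+n-1}.
\end{equation}
These relations say precisely that the solution of (\ref{F}) is
\begin{equation}\label{FG}
F(x,y)=\sum_{j\ge1,\,n\ge0}G_{jn}\frac{(-x)^{j-1}}{(j-1)!}\frac{y^n}{n!}.
\end{equation}

\begin{lemma}
Suppose that all Taylor coefficients of $\chi=e^{kz}\sum_{j\le n}b_j(z)k^j$ lie in $W$, where $b_j\in\C[[z]]$, $n\ge 0$ and $b_n=1$. Then $\chi=K\psi$ for a monic differential operator $K$ of order $n$ with coefficients in $\C[[z]]$.
\end{lemma}

{\it Proof.} Since $\psi^{(i)}=e^{kz}(k^i+\dots)$, we can choose $K$ so that $\chi-K\psi=e^{kz}O(k^{-1})$. The first non-zero Taylor coefficient of this difference would be an element of $W$ of the form $O(k^{-1})$. So the difference vanishes. $\Box$

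\medskip

For later use we include the KdV time. Let $u(z,t)\in\C[[z,t]]$ be the formal solution of (\ref{kdv}) with initial value $u$, and put $\xi=kz+k^3t$. As is well known (see \cite{SW}), $\psi$ extends to a series $e^{\xi}(1+\sum a_j(z,t)k^{-j})$ satisfying
$$L\psi=-k^2\psi,\qquad \psi_t=\psi_{zzz}-\tfrac32u\psi_z-\tfrac34u_z\psi .$$
Its Taylor coefficients in $z,t$ still lie in $W$. Denote by $(\cdot)_+$ the part of a series with non-negative powers of $k$, and define polynomials $e_n(z,t)$ and $B_{nj}(z,t)$ by
$$e^\xi=\sum_{n\ge0}e_nk^n,\qquad e^\xi\,(e^{-\xi}k^{-j})_+=\sum_{n\ge0}B_{nj}k^n\quad(j\ge1).$$
If $z$ and $t$ have weights $1$ and $3$, then $B_{nj}$ is homogeneous of weight $n+j$. Therefore $\det(I+BG)$ is a well-defined element of $\C[[z,t]]$.

\begin{lemma}
We have $u(z,t)=-2\partial_z^2\log\det(I+BG)$, and at $t=0$ this determinant equals $\tau_M(z)$. If $M$ is entire then so is $\tau_M$, and the map $M\mapsto\tau_M$ is continuous for locally uniform convergence.
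\end{lemma}

{\it Proof.} Write $\psi=\sum y_n(z,t)\phi_n$, and let $y$, $e$ be the columns $(y_n)$, $(e_n)$. Multiplying the identity $(e^{-\xi}\psi)_+=1$ by $e^\xi$, we get $(I+BG)y=e$. The coefficient of $k^{-1}$ in $e^{-\xi}\psi$ is $a_1=\tilde eGy$, where $\tilde e$ is the row with entries $\tilde e_j=e_{j-1}(-z,-t)$. Differentiating the definition of $B$ gives $\partial_zB=-e\tilde e$. Hence
$$\partial_z\log\det(I+BG)=-\tilde eG(I+BG)^{-1}e=-a_1,$$
which proves the first claim.

At $t=0$ we have
\begin{equation}\label{B}
B_{nj}=-\int_0^z\frac{x^n}{n!}\frac{(-x)^{j-1}}{(j-1)!}\,dx .
\end{equation}
Expand $\det(I+BG)$ in principal minors. By (\ref{FG}) and the Cauchy--Binet formula this is the series (\ref{tau}).

If $M$ is entire, the Neumann series for (\ref{F}) converges locally uniformly in $\C^2$. The series (\ref{tau}) then converges locally uniformly by Hadamard's bound $n^{n/2}\max|F|^n$ for the determinant. Both convergences are uniform over locally bounded families of $M$, which gives the continuity. $\Box$

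\section{Trivial monodromy and the growth of the coefficients $m_j$.}

For an arbitrary meromorphic potential there is no reason for $M$ to be entire. The next lemma shows how trivial monodromy makes it so. We assume only that the solutions are single-valued.

\begin{lemma}
Let $u$ be holomorphic outside a discrete set $E$ with $0\notin E$, and let all solutions of $L\psi=\lambda\psi$ be single-valued in $\C\setminus E$ for all $\lambda$. Choose angles $\theta_p$ with $\pi(p-1)/32<\theta_p<\pi p/32$, $p=1,\dots,64$. Suppose that the circle $|z|=r$ and the radii $[0,re^{i\theta_p}]$ avoid $E$, and that $|u|\le Q^2$ on them for some $Q>0$. Then for all $j\ge1$
\begin{equation}\label{est}
|m_j|\le(4Q)^{j+1}+21\,j!\,(2/r)^{j+1}.
\end{equation}
In particular, $M$ is entire.
\end{lemma}

{\it Proof.} We construct an actual Weyl function for each radius, compare the neighbouring ones, and apply Cauchy's theorem.

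Put $z_p=re^{i\theta_p}$ and
$$S_p=\{k:\ |k|\ge4Q,\ \ {\rm Re}\,(ke^{i\theta_p})\le-|k|/2\}.$$
For $k\in S_p$ we solve $f'+f^2=u+k^2$ on $[0,z_p]$ with the condition $f(z_p)=k$. For $h=f-k$ this is the integral equation
$$h(z)=-\int_z^{z_p}e^{2k(\zeta-z)}\big(u(\zeta)-h(\zeta)^2\big)\,d\zeta .$$
The exponential has modulus at most $e^{-|k||\zeta-z|}$. So the right-hand side is a contraction of the ball $\sup|h|\le2Q^2/|k|$, and we obtain a solution which is holomorphic in $k$ and satisfies
\begin{equation}\label{h}
|h|\le2Q^2/|k|\le|k|/8 .
\end{equation}
Put $\mu_p(k)=f(0)$.

The series $m(k)$ is the asymptotic expansion of $\mu_p(k)$ in $S_p$. Indeed, the truncation $\hat f=k+\sum_{j\le n}f_jk^{-j}$ satisfies the Riccati equation on the radius up to $O(k^{-n})$. So $\delta=f-\hat f$ satisfies
$$\delta'+(f+\hat f)\delta=O(k^{-n}),\qquad \delta(z_p)=O(k^{-1}).$$
For large $k\in S_p$ we have ${\rm Re}\,((f+\hat f)e^{i\theta_p})\le-|k|/2$, and integration from $z_p$ to $0$ gives $\delta(0)=O(k^{-n-1})$.

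Let $\psi_p$ be the solution of $L\psi=-k^2\psi$ with $\psi_p(0)=1$ and $\psi_p'(0)=\mu_p(k)$. On $[0,z_p]$ it equals $\exp\int_0^zf$. By (\ref{h}),
$$|\psi_p(z_p)|=|\psi_p'(z_p)/k|\le e^{-3|k|r/8}.$$
Now let $k\in S_p\cap S_{p+1}$, the indices being taken modulo $64$. The arc from $z_{p+1}$ to $z_p$ has length less than $r/5$. Along it the vector $(\psi,\psi'/k)$ satisfies a linear system whose matrix has norm at most $\frac{17}{16}|k|$ in the maximum norm. So this vector grows by a factor of at most $e^{|k|r/4}$.

Since $\psi_{p+1}$ is {\it single-valued}, its continuation to $z_p$ along $[0,z_{p+1}]$ and the arc coincides with its continuation along $[0,z_p]$. We may therefore compute the Wronskian of $\psi_p$ and $\psi_{p+1}$ both at $0$ and at $z_p$, which gives
\begin{equation}\label{jump}
|\mu_{p+1}(k)-\mu_p(k)|\le2|k|\,e^{-|k|r/2}.
\end{equation}

Cut the region $|k|\ge4Q$ along the rays $\arg k=\pi-\theta_p$. Define $\mu=\mu_p$ between the $p$-th and the $(p+1)$-th rays; this sector lies in $S_p\cap S_{p+1}$. By the asymptotic expansion,
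$$m_j=\lim_{T\to\infty}\frac1{2\pi i}\oint_{|k|=T}(\mu(k)-k)\,k^{j-1}dk .$$
Apply Cauchy's theorem in each sector. By (\ref{h}) the circle $|k|=4Q$ contributes at most $(4Q)^{j+1}$. By (\ref{jump}) the jumps on the rays contribute at most
$$\frac{64}{\pi}\int_0^\infty s^je^{-sr/2}ds\le21\,j!\,(2/r)^{j+1}.$$
This proves (\ref{est}).

Suitable circles and radii exist for arbitrarily large $r$, and for each of them (\ref{est}) gives $\limsup(|m_j|/j!)^{1/j}\le2/r$. Hence $M$ is entire. $\Box$

\medskip

{\bf Corollary.} {\it Under the hypothesis of Lemma 3, $u=-2(\log\tau_M)''$ and $u$ has trivial monodromy. Any limit of potentials with trivial monodromy has trivial monodromy.}

\medskip

Indeed, by Lemma 2 the functions $u$ and $-2(\log\tau_M)''$ have the same Taylor series at $0$, so they coincide. Thus the singularities of $u$ are double poles, and at such points single-valued solutions are meromorphic by Fuchs's theorem. For the second claim, note that the monodromy matrix along a closed curve depends continuously on the values of the potential on that curve. So the solutions for a limit potential are single-valued outside a discrete set, and the first claim applies.

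\section{Approximation by Darboux transformations and the Stieltjes relations.}

Let $\G$ be the space of series $x=\sum_{j\ge0}x_jk^{-j}$ for which all the norms
$$\|x\|_R=\sum_j|x_j|\frac{R^j}{j!},\qquad R>0,$$
are finite. Thus $M$ is entire if and only if $m-k\in\G$, and convergence in $\G$ means locally uniform convergence of the Borel transforms. The norms are submultiplicative, and the truncations of any $x\in\G$ converge to $x$. Multiplication by $k$ is continuous on the series without constant term.

\begin{lemma}
Let $x\in\G$ have no constant term. For any $\gamma$ the series $(1+x)^\gamma$ belongs to $\G$ and depends continuously on $x$. If moreover $|x_j|\le C^j(j!)^s$ with $0\le s<1$, then the coefficients of $(1+x)^{-1}$ satisfy such a bound with the same $s$.
\end{lemma}

{\it Proof.} Put $X(y)=\sum|x_j|y^{j-1}/(j-1)!$. The corresponding function for $x^n$ is majorised by the $n$-fold convolution of $X$, which on $[0,R]$ is at most $X(R)^ny^{n-1}/(n-1)!$. Hence $\|x^n\|_R\le(RX(R))^n/n!$, and the binomial series converges uniformly on bounded sets.

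For the second claim use $i!\,j!\le(i+j)!$. It shows that the coefficients of $(1+x)^{-1}$, divided by $(j!)^s$, are majorised by those of the convergent series $(1-\sum_{j\ge1}C^jk^{-j})^{-1}$. $\Box$

\begin{lemma}
Let $u_0$ have trivial monodromy and be regular at $0$, and let $M$ be any entire function with $M(0)=0$. There are potentials $u_n$, regular at $0$ and obtained from $u_0$ by finitely many Darboux transformations at the level zero, such that $M_n\to M$ locally uniformly.
\end{lemma}

{\it Proof.} Let $m^0$ be the formal Weyl function of $u_0$, and let $m$ be the series corresponding to $M$. By Lemma 3 we have $m^0-k\in\G$. Write
\begin{equation}\label{D}
m=A+kD,\qquad m^0=A^0+kD^0,
\end{equation}
where $A,D,A^0,D^0\in\G$ are even in $k$, and $D$, $D^0$ have constant term $1$. Put $d=(D^0/D)^{1/2}$ and $c=dA-A^0/d$. These are even elements of $\G$ by Lemma 4, and
$$g\begin{pmatrix}1\\m^0\end{pmatrix}=d\begin{pmatrix}1\\m\end{pmatrix},\qquad\text{where}\quad g=\begin{pmatrix}d&0\\c&d^{-1}\end{pmatrix}.$$
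Let $X_+(a)$ and $X_-(a)$ be the upper and lower unipotent $2\times2$ matrices with off-diagonal entry $a$. Then
$$g=X_-(c/d)\,X_+(d)\,X_-(-1/d)\,X_+(d-1)\,X_-(1)\,X_+(-1).$$
For $n\ge1$ truncate each argument after the term $k^{-2n}$. We obtain matrices
$$g_n\in SL_2(\C[k^{-2}]),\qquad g_n=g+O(k^{-2n-2}),\qquad g_n\to g\ \text{ in }\G .$$
Define $P_n,R_n$ by $(P_n,R_n)^T=g_n(1,m^0)^T$ and put $m^{(n)}=R_n/P_n$. Then $P_n=1+O(k^{-2})$ and $m^{(n)}=k+O(k^{-1})$. Moreover $P_n-d\to0$ and $R_n-dm\to0$, so by Lemma 4
$$m^{(n)}-m=\frac{(R_n-dm)-m(P_n-d)}{P_n}\to0\quad\text{in }\G .$$

Let $u_n\in\C[[z]]$ be the potential with formal Weyl function $m^{(n)}$. It remains to show that it is a Darboux transform of $u_0$. Let $L_n,\psi_n,W_n$ and $L_0,\psi_0,W_0$ be the objects of Section 2 for $u_n$ and $u_0$. Choose $N$ so that the matrix $k^{2N}g_n$ is polynomial in $k^2$. Since $\det g_n=1$, the same is true of $k^{2N}g_n^{-1}$. Therefore
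$$k^{2N}P_nW_n\subset W_0,\qquad k^{2N}P_n^{-1}W_0\subset W_n .$$
By Lemma 1 there are monic differential operators $K,\tilde K$ of order $2N$ such that
$$k^{2N}P_n\psi_n=K\psi_0,\qquad k^{2N}P_n^{-1}\psi_0=\tilde K\psi_n .$$
A differential operator independent of $k$ which annihilates $\psi_0$ is zero. Hence
$$L_nK=KL_0,\qquad \tilde KK=L_0^{2N}.$$
So the $2N$-dimensional kernel of $K$ in $\C[[z]]$ lies in the kernel of $L_0^{2N}$ and consists of convergent series. The operator $L_0$ preserves this kernel and is nilpotent on it. Choose a basis $y_1,\dots,y_{2N}$ such that each $L_0y_i$ is a combination of $y_1,\dots,y_{i-1}$.

Now $L_0y_1=0$, so $y_1$ defines a Darboux transformation at the level zero, with the intertwining operator $\partial-y_1'/y_1$. The image of $y_2$ under this operator is a non-zero solution of the transformed equation at the level zero, and it defines the next transformation. Continue in this way. The product of the $2N$ intertwining operators is monic and has the same kernel as $K$, so it equals $K$. The last transformed operator $\hat L$ satisfies $\hat LK=KL_0=L_nK$, and thus $\hat L=L_n$. $\Box$

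\medskip

{\it Proof of Theorem 3.} If $u$ has trivial monodromy, then $M$ is entire and $u=-2(\log\tau_M)''$ by Section 3. In particular the map is injective.

Conversely, let $M$ be entire with $M(0)=0$, and apply Lemma 5 with $u_0=0$. By Lemma 2 we have $\tau_{M_n}\to\tau_M$ locally uniformly. So $u_n\to u=-2(\log\tau_M)''$ outside the zeroes of $\tau_M$, and $u$ has trivial monodromy by the Corollary. It is regular at $0$ because $\tau_M(0)=1$, and by Lemma 2 it corresponds to $M$. $\Box$

\medskip

{\it Proof of Theorem 1.} All the limits in question have trivial monodromy by the Corollary. Conversely, let $u$ have trivial monodromy. Subtracting $\lambda_0$ from both potentials and shifting $z$, we may assume that $\lambda_0=0$ and that $u$ and $u_0$ are regular at $0$. The function $M$ of $u$ is entire by Lemma 3. Lemma 5 gives Darboux transforms $u_n$ of $u_0$ with $M_n\to M$. Then $\tau_{M_n}\to\tau_M$, and so $u_n\to u$. For $u_0=0$ the $u_n$ are Adler--Moser potentials. $\Box$

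\medskip

{\it Proof of Theorem 2.} We use two facts from \cite{V} (Lemma 2 and Theorem 4 there).
\begin{itemize}
\item If $f$ has simple poles with integer residues, then $f'+f^2$ has trivial monodromy if and only if (\ref{st}) holds.
\item The potential $f_1'+f_1^2$ has trivial monodromy for every meromorphic solution of an odd chain (\ref{dc}).
\end{itemize}

Suppose that $f$ is a limit of such functions $f_1$. Then $u=f'+f^2$ has trivial monodromy by the Corollary. The solution $\exp\int f$ of $L\psi=0$ is therefore meromorphic. So $f$ has simple poles with integer residues, and (\ref{st}) follows.

Conversely, let $f$ satisfy the relations and, after a shift, be regular at $0$. Put $u=f'+f^2$ and $u_0=v'+v^2$, where $v=\alpha z/2$. Let $u_n\to u$ be as in the proof of Theorem 1. Let $y_n$ solve $L_ny_n=0$ with $y_n(0)=1$, $y_n'(0)=f(0)$, and put $\varphi_n=y_n'/y_n$. By continuous dependence on the potential, $\varphi_n\to f$ outside the poles of $f$.

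In terms of $U_i=f_i'+f_i^2$ the chain (\ref{dc}) reads $U_{i+1}=-f_i'+f_i^2+\alpha_i$. If $w_1,\dots,w_\ell$ define the Darboux transformations leading from $u_0$ to $u_n$, then the sequence
$$\varphi_n,\ -\varphi_n,\ -w_\ell,\dots,-w_1,\ v,\ w_1,\dots,w_\ell$$
is a meromorphic solution of the chain of period $2\ell+3$. Here $\alpha_i=\alpha$ at the position of $v$, and all other $\alpha_i$ vanish. For $\alpha=0$ all these functions are rational, since the solutions at the level zero for an Adler--Moser potential are rational \cite{AM}. $\Box$

\medskip

{\bf Remark.} Theorem 1 extends to potentials $u$ with trivial monodromy in any simply connected domain. Take a compact subset with connected complement, and let $u_*$ be the sum of the principal parts of $u$ there. By Runge's theorem with interpolation, $u-u_*$ can be approximated by polynomials $p$ having the same Taylor coefficients up to order $2n-1$ at each pole of the form (\ref{loc}). The potentials $u_*+p$ satisfy (\ref{loc}) in the whole plane, and Theorem 1 applies to them.

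\section{The order of growth and the KdV equation.}

Recall that $M$ has order at most $\sigma$, where $\sigma\ge1$, if and only if for each $\sigma'>\sigma$
\begin{equation}\label{gev}
|m_j|\le C^j(j!)^s,\qquad s=1-1/\sigma'.
\end{equation}
Below $C$ denotes various constants.

\medskip

{\it Proof of $\sigma\le\rho$.} Let $\rho<\rho'<\infty$. By Gundersen's estimates (\cite{G}, Corollaries 1 and 2), applied to $\tau=\tau_M$,
$$|\tau'/\tau|\le|z|^{\rho'-1},\qquad|\tau''/\tau|\le|z|^{2\rho'-2}$$
for large $|z|$ on almost every ray from $0$, and also on all large circles $|z|=r$ with $r$ outside a set of finite logarithmic measure. (For polynomial $\tau$ this is obvious.) Fix $64$ such rays, free of poles and placed as in Lemma 3. For large $j$ choose such a circle with $j^{1/\rho'}\le r\le2j^{1/\rho'}$. Then Lemma 3 applies with $Q=Cr^{\rho'-1}$ and gives $|m_j|\le C^jj^{j(1-1/\rho')}$. Hence $\sigma\le\rho'$. $\Box$

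\medskip

{\it Proof of $\rho\le2\sigma$.} Assume (\ref{gev}). By (\ref{D}), $D=1+\sum_{i\ \rm odd}m_ik^{-i-1}$. Write $1/D=\sum\delta_ik^{-i}$. Then (\ref{G}) gives $G_{jn}=\sum_{i<n}\delta_im_{j+n-1-i}$ for odd $n$. By Lemma 4,
\begin{equation}\label{Gb}
|G_{jn}|\le C_1^{j+n}(j!\,n!)^s .
\end{equation}
For $t=0$ and $|z|\le r$, formula (\ref{B}) gives $|B_{nj}|\le r^{n+j}/(n!\,j!)$. Conjugate $BG$ by the diagonal matrix with entries $(2C_1)^n(n!)^s$. The entry in position $(n,n')$ of the resulting matrix is at most
$$2^{-n'}H(r)\,\frac{(2C_1r)^n}{(n!)^{1/\sigma'}},\qquad\text{where}\quad H(r)=\sum_j\frac{(C_1r)^j}{(j!)^{1/\sigma'}}\le e^{Cr^{\sigma'}}\quad (r\ge1).$$
These bounds are summable. So the finite sections of the determinant converge locally uniformly, and their limit has the Taylor series $\tau_M$. A determinant is bounded by the product of the sums of the moduli in its rows. Therefore
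$$\log|\tau_M(z)|\le\sum_{n\ge0}\log\Big(1+2H(r)\frac{(2C_1r)^n}{(n!)^{1/\sigma'}}\Big).$$
Every term is $O(r^{\sigma'})$. For $n\ge Cr^{\sigma'}$, with $C$ large enough, the $n$-th term is less than $2^{-n}$. The sum is thus $O(r^{2\sigma'})$. $\Box$

\medskip

{\it Sharpness.} For $u=z^d$ we have $\rho=d+2$. Lemma 3 with $Q=r^{d/2}$ and $r=j^{2/(d+2)}$ gives $\sigma\le(d+2)/2$. Hence $\rho=2\sigma$.

For the other extreme fix $q>1$ and put $\kappa_\nu=2^\nu$, $\varepsilon_\nu=\exp(-\kappa_\nu^q)$ for $\nu\ge1$. For a finite set $S$ of indices let
$$c_S=\prod_{\nu\in S}\varepsilon_\nu\prod_{\substack{\mu,\nu\in S\\ \mu<\nu}}\Big(\frac{\kappa_\mu-\kappa_\nu}{\kappa_\mu+\kappa_\nu}\Big)^2 .$$
The $N$-soliton solution of (\ref{kdv}) is $-2\partial_z^2\log\tau_N$, where (see \cite{H,SW})
$$\tau_N(z,t)=\sum_{S\subset\{1,\dots,N\}}c_S\prod_{\nu\in S}e^{2\kappa_\nu z+2\kappa_\nu^3t}.$$
For $t=0$ and $|z|\le r$ the sum of the moduli of the terms is at most $\prod_\nu(1+\exp(2\kappa_\nu r-\kappa_\nu^q))$. Separating the factors with $\kappa_\nu^{q-1}\le4r$, we see that the logarithm of this product is $O(r^{q/(q-1)})$. So $\tau_N(z,0)$ converges to an entire function $\tau$, positive on the real axis. By the Corollary, $u=-2(\log\tau)''$ has trivial monodromy, and its order satisfies $\rho\le q/(q-1)$.

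The $N$-soliton potential has the eigenfunction $e^{kz}w(z,k)$, where $w\to1$ as $z\to-\infty$ and the value of $w$ at $z=0$ is
$$w(k)=\frac1{\tau_N(0,0)}\sum_Sc_S\prod_{\nu\in S}\frac{k-\kappa_\nu}{k+\kappa_\nu}.$$
Computing the Wronskian of the eigenfunctions for $k$ and $-k$ at $z=-\infty$ and at $z=0$, we find $1/D=w(k)w(-k)$. The residue of $w$ at $-\kappa_\nu$ is $-2\kappa_\nu\varepsilon_\nu w(\kappa_\nu)$, so
$$\frac1D=1+\sum_{\nu\le N}\frac{4\kappa_\nu^2\,\varepsilon_\nu\,w(\kappa_\nu)^2}{k^2-\kappa_\nu^2}.$$
Since $\prod(1+\varepsilon_\nu)<1.2$, we have $w(\kappa_\nu)>1/2$. Thus $\delta_{2j}\ge\varepsilon_\nu\kappa_\nu^{2j}$ for all $j\ge1$ and $\nu\le N$.

Each $\delta_{2j}$ is a polynomial in the derivatives of the potential at $0$, so these inequalities hold for the limit $u$ and all $\nu$. Taking $\kappa_\nu$ between $j^{1/q}/2$ and $j^{1/q}$, we get $\delta_{2j}\ge(4e)^{-j}j^{2j/q}$ for large $j$. By Lemma 4 the bound (\ref{gev}) is then possible only for $s\ge1/q$. So $\sigma\ge q/(q-1)$, and therefore
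$$\sigma=\rho=\frac q{q-1}.$$
Theorem 4 is proved.

\medskip

{\it Proof of Theorem 5.} Let $\rho<3/2$. By Theorem 4 the bounds (\ref{gev}) and (\ref{Gb}) hold with some $s<1/3$. For $(z,t)$ in a bounded set, Cauchy's inequality on the circle $|k|=n^{1/3}$ gives $|e_n|\le C^n(n!)^{-1/3}$. Since
$$B_{nj}=\sum_{i=0}^ne_{n-i}(z,t)\,e_{i+j}(-z,-t),$$
it follows that $|B_{nj}|\le C^{n+j}(n!\,j!)^{-1/3}$. After the same diagonal conjugation as above, the entries of $BG$ are bounded by $2^{-n'}C^{n+1}(n!)^{s-1/3}$, which is summable. So $\tau(z,t)=\det(I+BG)$ is entire in $\C^2$, and by Lemma 2 it gives the required solution.

Now let $\rho>3/2$, and take the potential $u$ constructed above with $q=\rho/(\rho-1)<3$. Suppose that it has a holomorphic KdV evolution $u(z,t)$ near $(z_0,0)$ for some real $z_0$. The Taylor coefficients of $u(z,t)$ are polynomials in those of its initial value, so they are the limits of the Taylor coefficients of the $N$-soliton solutions $u_N$.

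Integrating (\ref{kdv}) from $z=-\infty$ gives
$$-8\,\partial_z\partial_t\log\tau_N=\partial_z^2u_N-3u_N^2 .$$
The right-hand side is a conserved density. A second integration therefore expresses $\partial_t^2\log\tau_N$ as a differential polynomial in $u_N$ which does not depend on $N$.

Let $T(t)$ be the coefficientwise limit of the Taylor series of $\tau_N(z_0,t)$. It exists because $\varepsilon_\nu$ decays faster than any exponential of $\kappa_\nu$. By the above, $(\log T)''$ is a convergent series, and hence so is $T$. But all terms of $\tau_N(z_0,t)$ have non-negative Taylor coefficients. So for small $t>0$ and every $\nu$
$$T(t)\ge\exp\big(-\kappa_\nu^q+2\kappa_\nu z_0+2\kappa_\nu^3t\big).$$
The right-hand side is unbounded in $\nu$ because $q<3$. This contradiction completes the proof. $\Box$

\section{Some open questions.}

By Theorem 4 the order of a potential determines the order of $M$ only up to a factor of two. It would be interesting to find a geometric condition on the poles which determines $\sigma$ exactly. For $M$ of exponential type this amounts to an intrinsic description of the Segal--Wilson class. It would also decide the solvability of KdV beyond the order $3/2$, where both cases occur: the potential $u=z$ has order $3$ and evolves as $2z/(2+3t)$.

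In Theorem 2 with $\alpha\ne0$ our approximating solutions are in general transcendental. Are the rational solutions, given by Wronskians of Hermite polynomials, already dense if affine changes of $z$ are allowed?

Finally, the algebra of Sections 2 and 4 has natural analogues for operators of higher order and for matrix potentials. We expect Theorems 1 and 3 to hold there as well. The missing step is a version of Lemma 3.

\end{document}
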